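# Orlov's conjecture on Rouquier dimension for flag varieties, reductive monoids, torus actions of complexity one and point blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured that the Rouquier dimension of the derived category of a smooth quasi-projective variety equals the dimension of the variety. We prove this for all generalized flag varieties, a case left open by Rouquier. In characteristic zero we also prove it for horospherical varieties, embeddings of reductive groups, varieties with a torus action of complexity one, and blow-ups of $\mathbb P^n$ in arbitrarily many distinct points. In characteristic $p$ we prove it for all globally $F$-regular varieties.

## 1. Introduction

Varieties are over an algebraically closed field $k$. We write $D^b(X)=D^b(\operatorname{coh}X)$, and all functors are derived. Let $\langle\mathcal G\rangle_r$ consist of the summands of objects built from finite sums of shifts of $\mathcal G$ with at most $r$ cones.

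The *Rouquier dimension* $\operatorname{Rdim}X$ is the least $r$ such that $D^b(X)=\langle\mathcal G\rangle_r$ for some $\mathcal G$. The *diagonal dimension* $\operatorname{Ddim}X$ is the least $r$ such that $\mathcal O_\Delta\in\langle A\boxtimes B\rangle_r$ for some $A,B\in D^b(X)$.

### Previously known results

Rouquier [Ro, §7] proved $\operatorname{Rdim}X\ge\dim X$ for every variety, and $\operatorname{Rdim}X\le2\dim X$ for smooth quasi-projective $X$. Orlov [Or] conjectured that $\operatorname{Rdim}X=\dim X$ in the latter case. The main known cases are:

- smooth affine varieties, quadrics and flag varieties of type A [Ro], where the other types are raised as a problem;
- curves [Or] and smooth quasi-affine varieties [Ol];
- del Pezzo surfaces and some Fano threefolds [BF], some Fermat examples [BFK], and examples from mirror symmetry [BC];
- blow-ups of $\mathbb P^2$ in at most nine points, of $\mathbb P^3$ in at most six, and of $\mathbb P^n$ in at most three, with variants for linear centres [Pi];
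- normal toric varieties [FH, HHL].

For varieties with rational singularities, Lank and Peng [LP] proved $\operatorname{Ddim}X\le2\dim X$.

### New results

**Theorem A.** *Let $\operatorname{char}k=0$. Then $\operatorname{Rdim}X=\dim X$ in each of the following cases.*

1. *$X$ has rational singularities and a faithful action of a torus of dimension $\dim X-1$.*
2. *$X$ is the blow-up of $\mathbb P^n$ in any finite set of distinct points, or the blow-up of a projective bundle over a smooth projective curve in a finite (possibly empty) set of points on distinct fibres.*
3. *$X$ is a normal horospherical variety, for example any flag variety $G/P$.*
4. *$X$ is a normal $G\times G$-equivariant embedding of a connected reductive group $G$, for example a wonderful compactification or a normal reductive monoid.*

Horospherical means that a connected reductive group acts with an open orbit whose stabilizer contains a maximal unipotent subgroup. Each of (1), (3) and (4) contains the toric theorem in characteristic zero.

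A normal variety in characteristic $p$ is *globally $F$-regular* if, for every effective divisor $D$, the map $\mathcal O_X\to F^e_*\mathcal O_X(D)$ splits for some $e$.

**Theorem B.** *If $X$ is a quasi-projective globally $F$-regular variety, possibly singular, then $\operatorname{Rdim}X=\operatorname{Ddim}X=\dim X$.*

This covers flag and Schubert varieties [LRT], projective embeddings of reductive groups [HT], and strongly $F$-regular affine varieties. It also covers the reductions modulo $p\gg0$ of every complex log Fano variety [SS].

Theorem B and §8 together settle Rouquier's problem.

**Corollary.** *In every type and every characteristic, $\operatorname{Rdim}G/P=\operatorname{Ddim}G/P=\dim G/P$.*

We do not settle Orlov's conjecture for arbitrary varieties.

### Method

Our proofs in characteristic zero share a feature with the extended convolution of Ito and Nolan [IN]: an operation that does not exist on a variety can still act on its derived category. They realize this in two ways, and both have analogues here.

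First, they take the closure of the graph of torus multiplication as a Fourier–Mukai kernel. We take the closure of the graph of a torus action composed with a power map. The resulting functor exhibits every object of $D^b(X)$ as a summand of one coming from a simpler variety (§§3–5).

Second, they place $X$ inside a monoid stack $[M/\mathbb G_m]$. They construct their operation from the coalgebra structure of its weight quiver, and return to $X$ by restricting quiver representations. We use their language of weight quivers to formulate a substitute for Frobenius in characteristic zero (§§7–8). No theorem of [IN] is needed in the proofs.

Several other ideas are borrowed. The inequality in §3 is that of Kawamata's $K$-inequality [Ka] and Voisin's $K$-correspondences [Vo]. Section 4 develops Orlov's use of slopes [Or]. Truncating a resolution of the diagonal comes from [Ro]. Generation by Frobenius pushforwards goes back to Bondal; see [BILMP]. Quantum Frobenius serves as a lift of Frobenius in [KL].

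## 2. Preliminaries

By Rouquier's lower bound, only upper bounds need proof. The next lemma is known; see [Ro, BF, LO, LP].

**Lemma 2.1.**

(a) *If $U\subset X$ is open, then $\operatorname{Rdim}U\le\operatorname{Rdim}X$.*

(b) *If $\pi:Y\to X$ is proper and $R\pi_*\mathcal O_Y=\mathcal O_X$, then $\operatorname{Rdim}X\le\operatorname{Rdim}Y$.*

(c) *$\operatorname{Rdim}X\le\operatorname{Ddim}X$.*

*Proof.* (a) Restriction is essentially surjective.

(b) For $N\gg0$, the fibre of $M=\pi_*\pi^*M\to\pi_*\tau^{\ge-N}\pi^*M$ lies in degrees below those of $M$. So this map is a split monomorphism.

(c) If $\mathcal O_\Delta\in\langle A\boxtimes B\rangle_r$, then $M$ is a summand of an object built with $r$ cones from $R\Gamma(M\otimes A)\otimes_kB$. This is a possibly infinite sum of shifts of $B$. For $M,B\in D^b(X)$, allowing infinite sums does not change the number of cones needed [LP, §3]. ∎

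Suppose $\operatorname{char}k=0$ and a connected linear group acts on a variety $X$ with rational singularities. Sumihiro's equivariant completion and Chow lemma, followed by equivariant resolution, give an equivariant resolution of $X$ that is open in a smooth projective variety with an action of the same group.

The varieties in Theorem A(3) and (4) are spherical, so they have rational singularities [Ti, §15]. By Lemma 2.1, **we may assume that $X$ is smooth and projective throughout the proof of Theorem A.** We also assume $n=\dim X\ge1$.

## 3. Transport along the closure of a graph

Let $\operatorname{char}k=0$. Let $\phi:X'\dashrightarrow X$ be a dominant rational map of smooth projective $n$-folds. Let $Z$ be a projective resolution of the closure of its graph, with projections $f:Z\to X'$ and $g:Z\to X$. Write $R_f$ and $R_g$ for their ramification divisors, the divisors of their Jacobians.

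**Proposition 3.1.** *If $R_f\le R_g$, then $\operatorname{Rdim}X\le\operatorname{Rdim}X'$.*

*Proof.* We have $f^!=\mathcal O(R_f)\otimes f^*$ and $g^!=\mathcal O(R_g)\otimes g^*$. Put $\Psi=f_*g^*$ and $\Theta=g_*f^!$. Consider the natural transformation of exact functors
$$\eta_M:\ M\to\Theta\Psi M=g_*\big(\mathcal O(R_f)\otimes f^*f_*g^*M\big)\to g_*\big(\mathcal O(R_g)\otimes g^*M\big)\to M.$$
The first map is the unit. The second combines the counit $f^*f_*\to\mathrm{id}$ with the inclusion $\mathcal O(R_f)\subset\mathcal O(R_g)$. The third is the trace $g_*g^!\to\mathrm{id}$.

Let $x\in X$ be general. Then $g$ is finite étale over a neighbourhood of $x$, and $f$ is an isomorphism over a neighbourhood of $f(g^{-1}x)$. Hence $\eta_{k(x)}$ is the trace of $1$, namely $\deg g\neq0$.

For a line bundle $L$, the map $\eta_L$ is a scalar. Naturality for a surjection $L\to k(x)$ shows that this scalar is $\deg g$. Line bundles generate $D^b(X)$, so $\eta$ is an isomorphism.

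Thus every $M$ is a summand of $\Theta\Psi M$. If $D^b(X')=\langle\mathcal G\rangle_r$, it follows that $D^b(X)=\langle\Theta\mathcal G\rangle_r$. ∎

**Lemma 3.2.** *Suppose $X'\to C'$ is a projective bundle over a curve, $X\to C$ is a morphism, and $\phi$ lies over a finite map $C'\to C$. Then it suffices to check $R_f\le R_g$ along the prime divisors not contracted by $g$.*

*Proof.* We have $R_f-R_g\sim g^*K_X-f^*K_{X'}$. A curve contracted by $g$ maps into a fibre of $X'\to C'$, where $-K_{X'}$ is ample. So $R_f-R_g$ is $g$-nef. Apply the negativity lemma [KM, Lemma 3.39] to the birational part of the Stein factorization of $g$. ∎

## 4. Projective bundles over curves

**Theorem 4.1.** *If $\pi:X\to C$ is a $\mathbb P^{n-1}$-bundle over a smooth projective curve, then $\operatorname{Rdim}X=n$.*

Choose $\mathcal O(1)$ so that $V=\pi_*\mathcal O(1)$ is globally generated. By the relative Beilinson theorem, the functor
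$$M\mapsto(M_j=\pi_*M(j))_{0\le j<n}$$
identifies $D^b(X)$ with the bounded derived category of coherent graded $\operatorname{Sym}V$-modules concentrated in degrees $0,\dots,n-1$. We call these degrees vertices. Evaluation at the vertex $j$ has an exact left adjoint $P_j$, given by $(P_jF)_i=\operatorname{Sym}^{i-j}V\otimes F$.

The Koszul resolution shows that $\operatorname{RHom}(M,N)$ is an iterated extension of the complexes
$$\operatorname{RHom}_C(\wedge^iV\otimes M_j,\ N_{i+j})[-i],\qquad i,j\ge0,\quad i+j<n.\tag{4.1}$$

For $a\in\mathbb Z$, let $\mathcal T_a$ be the torsion class of sheaves on $C$ whose nonzero locally free quotients all have slope $>a$. It is stable under tensoring with $V$. So the vertexwise $\mathcal T_a$-torsion parts of a module form a submodule.

Tilting therefore gives a bounded t-structure on $D^b(X)$ with aisle
$$\mathcal U_a=\{M:\ \mathcal H^{>0}(M_j)=0\text{ and }\mathcal H^0(M_j)\in\mathcal T_a\text{ for all }j\}.$$
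We use the same notation on $D^b(C)$. Membership in $\mathcal U_a$, and in its right orthogonal $\mathcal U_a^\perp$, is tested vertexwise. We have $\mathcal U_b\subset\mathcal U_a$ for $b\ge a$, and $\mathcal U_a[1]\subset\mathcal U_b$ for all $a,b$.

**Lemma 4.2.** *There is an integer $c>0$ such that, for all $a$:*

(i) *$\operatorname{Hom}(M,N[n])=0$ for $M\in\mathcal U_a^\perp$ and $N\in\mathcal U_{a+c}$.*

(ii) *There is $\mathcal G_a\in\mathcal U_{a-c}$ such that every $N\in\mathcal U_a$ receives a map from a finite sum of copies of $\mathcal G_a$ with cone in $\mathcal U_{a-c}[1]$.*

*Proof.* Let $\gamma$ be the genus of $C$. Choose $c\ge5\gamma+3$ such that each $W_i=(\wedge^iV\otimes\omega_C)^\vee$ is a quotient of a sum of line bundles of degree $\ge-c$.

(i) By Serre duality, the degree $n$ cohomology of (4.1) is dual to
$$\operatorname{Hom}(N_{i+j}\otimes W_i[n-1-i],\,M_j).$$
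The first argument lies in $\mathcal U_a$, so this group vanishes.

(ii) Fix line bundles $A$ of degree $2\gamma+1$ and $L$ of degree $a-4\gamma$. First let $N\in\mathcal U_a\subset D^b(C)$, and put $N'=N\otimes L^{-1}$. The slope bounds show that $\mathcal H^0(N')$ is globally generated and that $H^1(N'\otimes A^{-1})=0$. The map $H^0(N')\to H^0(\mathcal H^0N')$ is onto because $C$ is a curve. Hence
$$Q=\operatorname{Cone}\big(H^0(N')\otimes\mathcal O_C\to N'\big)$$
lies in degrees $\le-1$.

A base-point-free pencil $0\to A^{-1}\to\mathcal O_C^2\to A\to0$ shows that $H^0(N')\otimes H^0(A)\to H^0(N'\otimes A)$ is onto. As $H^1(A)=0$, we get
$$H^1(\mathcal H^{-1}Q\otimes A)=H^0(Q\otimes A)=0.$$
By Riemann–Roch, every quotient bundle of $\mathcal H^{-1}Q$ has slope $\ge-\gamma-2$. So $Q\otimes L\in\mathcal U_{a-c}[1]$.

On $X$, put $\mathcal G_a=\bigoplus_jP_jL$ and use the evaluation map $\operatorname{Hom}(\mathcal G_a,N)\otimes\mathcal G_a\to N$. At the vertex $j$, its source is the direct sum of $\operatorname{Hom}(L,N_j)\otimes L$ and a sheaf in $\mathcal T_{a-c}$. So its cone there is an extension of two objects of $\mathcal U_{a-c}[1]$. ∎

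*Proof of Theorem 4.1.* Put $b=(n+2)c$. For $0\le r\le n+1$ define aisles
$$\mathcal V^r_{2i}=\mathcal U_{-rc}[i+r],\qquad\mathcal V^r_{2i+1}=\mathcal U_{b-rc}[i+r].$$
For fixed $r$ they decrease as the lower index grows. Let $\mathcal G=\bigoplus_{r=0}^n(\mathcal G_{-rc}\oplus\mathcal G_{b-rc})$.

Given $M\in D^b(X)$, let $F_tM$ be its truncation into $\mathcal V^0_t$. Then $\operatorname{gr}_tM\in(\mathcal V^0_{t+1})^\perp$. Choose $t_0\le t_1$ with $F_{t_0}M=M$ and $F_{t_1+1}M=0$.

We work in the filtered derived category, that is, the derived category of diagrams $F_{t_1}\to\dots\to F_{t_0}$. The functor $F_t$ has a left adjoint $Y\mapsto Y\{t\}$, where $Y\{t\}$ equals $Y$ in positions $\le t$ and $0$ elsewhere.

We construct filtered maps $M=N^0\to N^1\to\dots\to N^{n+1}$ with $F_tN^r\in\mathcal V^r_t$. Given $N^r$, Lemma 4.2(ii) provides maps $Y_t\to F_tN^r$ such that $Y_t\in\langle\mathcal G\rangle_0$, and both $Y_t[1]$ and the cone lie in $\mathcal V_t^{r+1}$. Set
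$$N^{r+1}=\operatorname{Cone}\Big(\bigoplus_tY_t\{t\}\to N^r\Big).$$
Then $F_tN^{r+1}$ is an extension of $\operatorname{Cone}(Y_t\to F_tN^r)$ and $\bigoplus_{t'>t}Y_{t'}[1]$. So it lies in $\mathcal V^{r+1}_t$.

At the last step we have
$$\operatorname{gr}_{2i}M\in\mathcal U_b^\perp[i],\qquad F_{2i}N^{n+1}\in\mathcal U_{b+c}[i+n],$$
$$\operatorname{gr}_{2i+1}M\in\mathcal U_0^\perp[i+1],\qquad F_{2i+1}N^{n+1}\in\mathcal U_c[i+1+n].$$
Lemma 4.2(i) gives $\operatorname{Hom}(\operatorname{gr}_tM,F_tN^{n+1})=0$ for all $t$. The filtered object $M$ is an iterated extension of the objects $(\operatorname{gr}_tM)\{t\}$. Hence $M\to N^{n+1}$ is zero.

Apply $F_{t_0}$. Then $M$ is a summand of the fibre of a composite of $n+1$ maps, each with fibre in $\langle\mathcal G\rangle_0$. So $M\in\langle\mathcal G\rangle_n$. ∎

## 5. Torus actions and blow-ups

### Proof of Theorem A(1)

Let $T=\mathbb G_m^r$ act faithfully on $X$, where $r=n-1$. After a further equivariant resolution, the rational quotient is a morphism $X\to C$ to a smooth projective curve. There is a $T$-stable open set $U\cong C_0\times T$ with $C_0\subset C$ open. Let $x_1,\dots,x_r$ be the coordinates on $T$.

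Let $D$ be one of the finitely many prime divisors in $X\setminus U$, and put $v=\operatorname{ord}_D$. If $D$ maps to a point of $C$, let $t$ be a uniformizer at that point. Otherwise let $t\in k(C)$ be any nonconstant function. Put $\nu_0=0$, $\nu_i=v(x_i)$, and
$$w(D)=v(t)+\sum_{i=0}^r\big(\nu_i-\min_j\nu_j\big).$$

*Claim: the form $\Omega=d\log t\wedge d\log x_1\wedge\dots\wedge d\log x_r$ has a simple pole along $D$.*

Since $v$ is $T$-invariant, we have $v(\sum c_\chi x^\chi)=\min v(c_\chi x^\chi)$ for $c_\chi\in k(C)$. So the group of Laurent monomials in $t,x_1,\dots,x_r$ has a basis $z_0,\dots,z_r$ with $v(z_0)=1$ and $v(z_i)=0$ for $i>0$. The same formula shows that the residues of $z_1,\dots,z_r$ are algebraically independent. Hence $dz_0\wedge\dots\wedge dz_r$ generates $\omega_X$ at the generic point of $D$. As $\Omega=\pm\bigwedge d\log z_i$, the claim follows.

Choose a positive integer $m$ with $m\ge w(D)$ for all $D$. Let $\Sigma\subset C$ be the set of points that are images of such divisors. Extract an $m$-th root of a function with simple zeros on $\Sigma$. This gives a cover $h:C'\to C$ with ramification index $m$ over $\Sigma$. Define
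$$\phi:X'=C'\times\mathbb P^r\dashrightarrow X,\qquad(q,[y_0:\dots:y_r])\mapsto\big(h(q),(y_1/y_0)^m,\dots,(y_r/y_0)^m\big)\in U.$$

We check the condition of Lemma 3.2. Let $\tilde D\subset Z$ be a prime divisor mapping onto a divisor $D\subset X$, with ramification index $e$. Then $\operatorname{ord}_{\tilde D}R_g=e-1$.

The map $h^{-1}(C_0)\times T\to U$ is finite, so over $U$ the graph closure is $h^{-1}(C_0)\times T$. If $D$ meets $U$, it follows that $\operatorname{ord}_{\tilde D}R_f=0$.

Otherwise the claim gives $\operatorname{ord}_{\tilde D}(g^*\Omega)=-e+(e-1)=-1$. Let $u$ be a uniformizer at the image of $\tilde D$ in $C'$, or put $u=1$ if $\tilde D$ dominates $C'$. Choose $j$ with $\nu_j$ minimal. At the generic point of $f(\tilde D)$, the sheaf $\omega_{X'}$ is generated by $u\prod_{i\ne j}(y_i/y_j)\cdot\phi^*\Omega$. Therefore
$$\operatorname{ord}_{\tilde D}R_f=\frac{e\,w(D)}m-1\le e-1.$$
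So $R_f\le R_g$. Proposition 3.1 and Theorem 4.1 give $\operatorname{Rdim}X\le n$. ∎

### Proof of Theorem A(2)

We may assume $n\ge2$. Let $\mathbb P(E)\to C$ be the bundle of lines in a vector bundle $E$ of rank $n$. Let $X$ be its blow-up in points on distinct fibres. Choose $t\in k(C)$ with simple zeros below these points, and define $h:C'\to C$ by $u^n=t$.

For each blown-up point, choose a local basis $e_0,\dots,e_{n-1}$ of $E$ in which the point is $[e_0]$. Let $E'\subset h^*E$ be spanned there by $e_0,u^{n-1}e_1,\dots,u^{n-1}e_{n-1}$, and be equal to $h^*E$ elsewhere. The natural map $\phi:X'=\mathbb P(E')\dashrightarrow X$ is given in homogeneous coordinates by
$$z_0=z_0',\qquad z_j=u^{n-1}z'_j\quad(j\ge1).$$

Away from the modified fibres, $\phi$ is a finite morphism, so Lemma 3.2 imposes no condition there. Each modified fibre of $X$ has two components, both of multiplicity one. Over each lies one non-contracted divisor of $Z$, along which $R_g$ has order $n-1$. We compute $R_f$ along these two divisors.

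- Over the exceptional divisor, $u$ and $r_j=z_j/(tz_0)$ for $j\ge1$ are coordinates at a general point. We have $z_j'/z_0'=ur_j$, so the Jacobian of $f$ is $u^{n-1}$.
- Over the strict transform of the fibre, $u$ and $w_i=z_i/z_1$ for $i\ne1$ are coordinates at a general point. We have $z_0'/z_1'=u^{n-1}w_0$ and $z_j'/z_1'=w_j$ for $j\ge2$. The Jacobian is again $u^{n-1}$.

Thus $R_f\le R_g$, and $\operatorname{Rdim}X\le n$ as before.

Finally, take any finite set of points in $\mathbb P^n$. Choose a linear subspace of codimension two missing these points and the lines joining them. Its blow-up is a $\mathbb P^{n-1}$-bundle over $\mathbb P^1$ in which the points lie on distinct fibres. Apply the case just proved and Lemma 2.1(b). ∎

## 6. Positive characteristic

*Proof of Theorem B.* Choose an ample line bundle $L$ and a section $s$ whose nonvanishing locus $X_s$ is nonempty, affine and smooth. Take a resolution $P_\bullet\to\mathcal O_\Delta$ by finite sums of line bundles $L^a\boxtimes L^b$. Put $Q=[P_n\to\dots\to P_0]$ and $K=\ker(P_n\to P_{n-1})$. There is a triangle
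$$Q\to\mathcal O_\Delta\xrightarrow{\ o\ }K[n+1].$$

Write $(0,m)$ for the twist by $\mathcal O\boxtimes L^m$. Taking the colimit along multiplication by $s$ gives
$$\varinjlim_m\operatorname{Ext}^{n+1}_{X\times X}(\mathcal O_\Delta,K(0,m))=\operatorname{Ext}^{n+1}_{X\times X_s}(\mathcal O_\Delta,K).$$
In $X\times X_s$ the diagonal is affine and a local complete intersection of codimension $n$. So the right side vanishes by the local-to-global spectral sequence.

Hence $s^mo=0$ for some $m$. This means that $s^m:\mathcal O_\Delta\to\Delta_*L^m$ factors through $Q(0,m)$.

Choose $e$ such that the map $\mathcal O_X\to F^e_*L^m$, $1\mapsto s^m$, splits. Push forward by the Frobenius of $X\times X$. The identity of $\mathcal O_\Delta$ then factors as
$$\mathcal O_\Delta\to\Delta_*F^e_*\mathcal O_X\to F^e_*\big(Q(0,m)\big)\to\Delta_*F^e_*L^m\to\mathcal O_\Delta.$$
Since $k$ is perfect, $F^e_*(A\boxtimes B)=F^e_*A\boxtimes F^e_*B$. So the middle object is a complex of $n+1$ sums of box products. Thus $\operatorname{Ddim}X\le n$, and Lemma 2.1(c) finishes the proof. ∎

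## 7. Frobenius on the weight quiver

From now on $\operatorname{char}k=0$. The *weight quiver* [IN] of a graded ring $R$ has vertex set $\mathbb Z$ and morphism spaces $R_{j-i}$. Its representations are graded modules. We run the argument of §6 with a Frobenius that exists only as a functor to a noncommutative deformation of this quiver.

Fix a prime $p$. Let $R$ be a commutative graded $\mathbb Z_{(p)}$-algebra generated in degree one, with finite free graded pieces. Assume that $\mathcal X=\operatorname{Proj}R$ is smooth of relative dimension $n$ and that $X=\mathcal X_k$ is connected. Fix $t\in R_1$ that is nonzero on $X$.

For $\ell=p^e$, let $\zeta\in k$ be a primitive $\ell$-th root of unity. The ring $\mathfrak o=\mathbb Z_{(p)}[\zeta]$ is a discrete valuation ring with uniformizer $1-\zeta$ and residue field $\mathbb F_p$. A bar denotes reduction to $\mathbb F_p$.

**Definition 7.1.** A *quantum Frobenius of order $\ell$* for $(R,t)$ consists of:

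- a graded associative $\mathfrak o$-algebra $S$ with finite free graded pieces and $\bar S=\bar R$;
- a homomorphism $\varphi:R\otimes\mathfrak o\to S$ with central image, such that $\varphi(R_j)\subset S_{\ell j}$ and $\bar\varphi(x)=x^\ell$;
- an element $s\in S_1$ and a graded automorphism $\sigma$ of $S$ such that
$$s^\ell=\varphi(t),\qquad xs=s\,\sigma(x)\ \ (x\in S),\qquad\sigma\varphi=\varphi,\qquad\bar\sigma=\mathrm{id}.$$

**Proposition 7.2.** *If a quantum Frobenius of order $p^e$ exists for every $e\ge1$, then $\operatorname{Ddim}X\le n$.*

*Proof.* **Step 1: choose a window independent of $\ell$.** Let $Y=\mathcal X_{\mathbb F_p}$. The bigraded $\bar R\otimes\bar R$-module $\bar J=\bigoplus_{i,j\ge0}\bar R_{i+j}$ is cyclic, and its sheaf on $Y\times Y$ is $\mathcal O_\Delta$. Choose a resolution $\bar P_\bullet\to\bar J$ by finitely generated free bigraded modules. Let $\bar K=\ker(\bar P_n\to\bar P_{n-1})$, with associated sheaf $\mathcal K$.

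The sheaves $\mathcal Ext^q(\mathcal O_\Delta,\mathcal K)$ are coherent on $\Delta$ and vanish for $q>n$. By Serre vanishing we can fix $m\ge1$ with
$$\operatorname{Ext}^{n+1}(\mathcal O_\Delta,\mathcal K(0,m))=0.$$

Next fix $N\ge0$ such that $\bar K_{i,j+m}\to R\Gamma(\mathcal K(i,j+m))$ is an isomorphism for all $i,j\ge N$. Let $\bar J_{\ge N}$ be the part of $\bar J$ in this window. It has a free resolution with all generators in the window. So its Ext groups into $\bar K(0,m)$ agree with those of the associated sheaves, and
$$\operatorname{Ext}^{n+1}_{\mathrm{gr}}(\bar J_{\ge N},\bar K(0,m))=0.\tag{7.1}$$

Let $\mu$ be the largest multiplicity of a component of $\operatorname{div}(t)$ on $X$. Now fix a quantum Frobenius of order $\ell>m\mu$.

**Step 2: deform.** Put $B=S\otimes_{\mathfrak o}S^{\mathrm{op}}$. Suppose a bigraded $B$-module has finite free pieces over $\mathfrak o$. Any resolution of its reduction by finitely generated free modules lifts to a resolution of the module. To see this, lift generators and apply Nakayama's lemma in each bidegree. The kernel again has finite free pieces and reduces to the given kernel, so the process continues.

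Apply this to $J=\bigoplus_{i,j\ge0}S_{i+j}$. We obtain $P_\bullet\to J$ lifting $\bar P_\bullet$, and a triangle
$$Q\to J\to K[n+1],\qquad Q=[P_n\to\dots\to P_0],$$
where $K$ lifts $\bar K$.

Let $J'$ be $J$ with right action $x*y=x\,\sigma^{-m}(y)$. It also reduces to $\bar J$. The map $x\mapsto xs^m$ is a $B$-module homomorphism $J'\to J(0,m)$.

Lift a free resolution of $\bar J_{\ge N}$ to one of $J'_{\ge N}$. Then $\operatorname{Ext}^*_{\mathrm{gr}}(J'_{\ge N},K(0,m))$ is computed by a complex of finite free $\mathfrak o$-modules. By (7.1), its reduction is exact in degree $n+1$. By Nakayama's lemma, so is the complex itself. Hence, in the derived category of bigraded $B$-modules,
$$s^m:J'_{\ge N}\to J(0,m)\quad\text{factors through }Q(0,m).\tag{7.2}$$

**Step 3: restrict to $X$.** For a bigraded $B$-module $M$, restrict along $\varphi$ to the vertices divisible by $\ell$. Let $\mathsf H(M)$ be the sheaf on $X\times X$ associated with $k\otimes_{\mathfrak o}\bigoplus_{i,j}M_{\ell i,\ell j}$. The functor $\mathsf H$ is exact.

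The $R\otimes\mathfrak o$-module $\bigoplus_iS_{\ell i+a}$ is finitely generated, by Nakayama's lemma. Its sheaf is $\mathfrak o$-flat, with special fibre $F^e_*\mathcal O_Y(a)$. It is therefore locally free of rank $\ell^n$. Write $\mathcal S_a$ for the induced bundle on $X$.

Since $\varphi$ is central and $\sigma\varphi=\varphi$, we have
$$\mathsf H(B(a,b))=\mathcal S_a\boxtimes\mathcal S_b,\qquad\mathsf H(J'_{\ge N})=\Delta_*\mathcal S_0,\qquad\mathsf H(J(0,m))=\Delta_*\mathcal S_m.$$
By (7.2), the map $\mathcal O_\Delta\to\Delta_*\mathcal S_m$, $1\mapsto s^m$, factors through a complex of $n+1$ sums of box products. It remains to split $\mathcal O_X\to\mathcal S_m$.

**Step 4: split by the trace.** Let $\operatorname{tr}:\mathcal S_0\to\mathcal O_X$ be the trace of left multiplication. Over $X_t$ the element $s$ is invertible. There we define
$$\psi:\mathcal S_m\to\mathcal O_X,\qquad\psi(x)=\ell^{-n}\operatorname{tr}(xs^{-m}).$$
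Then $\psi(s^m)=1$. We show that $\psi$ extends to $X$.

Let $w\in R_1$ and $x\in\mathcal S_m(X_w)$, and put $y=xs^{-m}$. Then
$$y^\ell=x\,\sigma^m(x)\cdots\sigma^{m(\ell-1)}(x)\,\varphi(t)^{-m}\in(w/t)^m\,\mathcal S_0(X_w).$$
Take a prime divisor of $X_w$ and extend its valuation to $\overline{k(X)}$. Every eigenvalue of $y$ has valuation at least $-m\mu/\ell>-1$. So does $\operatorname{tr}(y)$. Since $\operatorname{tr}(y)\in k(X)$, its valuation is therefore nonnegative. As $X$ is normal, $\psi(x)$ is regular. ∎

## 8. Flag varieties and reductive monoids

### Facts on quantum groups

Let $G$ be connected reductive, with character lattice $\Lambda$ and dominant weights $\Lambda^+$. For a commutative $\mathbb Z[v^{\pm1}]$-algebra $A$, let $\dot U_A$ be Lusztig's modified quantum group. Its canonical basis is partitioned as $\bigsqcup_{\lambda\in\Lambda^+}\dot B[\lambda]$. Let $V_A(\lambda)$ be the Weyl module, with generator $\eta_\lambda$.

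We use the following facts from [L1, Chapters 3, 29, 31, 35] and [L2, §§1, 3, 4].

**(Q1)** The span $\mathbf O_A\subset\operatorname{Hom}_A(\dot U_A,A)$ of the dual canonical basis is a finitely generated Hopf algebra, compatible with base change. It is spanned by the matrix coefficients $c_{\xi,x}$ of unital modules that are finite free over $A$. These multiply by $c_{\xi,x}c_{\xi',x'}=c_{\xi\otimes\xi',x\otimes x'}$. For $v=1$, it is the coordinate ring of the split group over $A$.

**(Q2)** Put $v_i=v^{d_i}$, where the $d_i$ symmetrize the Cartan matrix. On vectors $x,x'$ of weights $\mu,\mu'$,
$$E_i^{(c)}(x\otimes x')=\sum_{a+b=c}v_i^{\,ab+b\langle\alpha_i^\vee,\mu\rangle}E_i^{(a)}x\otimes E_i^{(b)}x',$$
$$F_i^{(c)}(x\otimes x')=\sum_{a+b=c}v_i^{\,ab-a\langle\alpha_i^\vee,\mu'\rangle}F_i^{(a)}x\otimes F_i^{(b)}x'.$$
The module map $V_A(\lambda+\mu)\to V_A(\lambda)\otimes V_A(\mu)$ sending $\eta_{\lambda+\mu}$ to $\eta_\lambda\otimes\eta_\mu$ is an $A$-split injection.

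**(Q3)** Let $p\ge5$ and $\ell=p^e$. Subscripts $\zeta$ and $1$ mean $A=\mathfrak o$ with $v=\zeta$ and $v=1$, respectively. There is an algebra map $\mathrm{Fr}:\dot U_\zeta\to\dot U_1$. It sends $E_i^{(a)}1_\mu$ to $E_i^{(a/\ell)}1_{\mu/\ell}$ if $\ell$ divides both $a$ and $\mu$, and to $0$ otherwise; likewise for $F_i$. There is a module map $V_\zeta(\ell\lambda)\to V_1(\lambda)^{\mathrm{Fr}}$ preserving generators. See [BS, §2.1] for this formulation.

Put $\varphi=\mathrm{Fr}^*:\mathbf O_1\to\mathbf O_\zeta$. If either tensor factor in (Q2) is pulled back along $\mathrm{Fr}$, the powers of $v_i$ in all nonzero terms equal $1$. So pullback respects tensor products, and the flip $V^{\mathrm{Fr}}\otimes V'\to V'\otimes V^{\mathrm{Fr}}$ is a module map. Hence $\varphi$ is an algebra homomorphism with central image.

Modulo $1-\zeta$, the map $\mathrm{Fr}$ is the $e$-th iterate of the corresponding map for $\ell=p$. The dual of that map is the $p$-th power map [BS, Theorem 2]. So $\bar\varphi(x)=x^\ell$.

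In each case below we construct graded subalgebras $R_A\subset\mathbf O_A[z]$, compatible with base change, with $X=\operatorname{Proj}R_k$ at $v=1$. We then take $p$ large and put
$$R=R_{\mathbb Z_{(p)}}\ \ (v=1),\qquad S=R_\zeta,\qquad\varphi(z)=z^\ell.$$
The equality $\bar S=\bar R$ is automatic.

### Proof of Theorem A(3)

Put $\nabla_A(\lambda)=\{c_{\xi,\eta_\lambda}\}\cong V_A(\lambda)^*$. By (Q2), $\nabla_A(\lambda)\nabla_A(\mu)=\nabla_A(\lambda+\mu)$. For the maximal unipotent subgroup $U$, the $G$-module $k[G/U]=\bigoplus_\lambda\nabla_k(\lambda)$ is multiplicity free.

Let $X$ be smooth, projective and horospherical. Choose a $G$-linearized ample line bundle whose section ring is generated in degree one. Lift a $U$-fixed point of the open orbit to the affine cone. The orbit map embeds the section ring in $k[G/U][z]$. By multiplicity freeness, its image is $R_k$, where
$$R_A=\bigoplus_{(j,\lambda)\in\Gamma}\nabla_A(\lambda)z^j$$
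for a monoid $\Gamma\subset\mathbb N\times\Lambda^+$ generated by finitely many elements with $j=1$.

Thus $R_A$ is generated in degree one, and $\operatorname{Proj}R$ is smooth for large $p$. By (Q3), $\varphi(\nabla_1(\lambda))\subset\nabla_\zeta(\ell\lambda)$, so $\varphi(R_j)\subset S_{\ell j}$.

Let $c_\lambda=c_{\eta_\lambda^*,\eta_\lambda}$ be the highest weight coefficient. Then $c_\lambda c_\mu=c_{\lambda+\mu}$ and $\varphi(c_\lambda)=c_{\ell\lambda}$. Fix $(1,\lambda_0)\in\Gamma$. Let $t\in R_1$ and $s\in S_1$ both be given by $c_{\lambda_0}z$. Then $s^\ell=\varphi(t)$.

Give $c_{\xi,\eta_\lambda}z^j$ the extra degree $\nu=\sum\nu_i\alpha_i$ when $\xi$ is supported on the weight space $\lambda-\nu$. This is an algebra grading of $S$. For such an element $x$, the products $xs$ and $sx$ are determined by their values on monomials in the $F_i^{(a)}$. By (Q2),
$$xs=\zeta^{-\sum_i\nu_id_i\langle\alpha_i^\vee,\lambda_0\rangle}\,sx.$$
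Let $\sigma$ act in degree $\nu$ by this scalar. Then $\bar\sigma=\mathrm{id}$. Also $\sigma\varphi=\varphi$, because $\varphi$ multiplies $\nu$ by $\ell$.

Proposition 7.2 gives $\operatorname{Ddim}X\le n$. This proves Theorem A(3) and, with Theorem B, the Corollary. ∎

### Proof of Theorem A(4)

Let $X\supset G$ be smooth and projective. Write $k[G]=\bigoplus_\lambda M(\lambda)$, where $M(\lambda)$ is the space of matrix coefficients of $V_k(\lambda)$.

**The monoid.** Since $\operatorname{Pic}G$ is finite, there is a very ample divisor $D_0$ supported on $X\setminus G$. The $G\times G$-module $H^0(D_0)\subset k[G]$ contains some $M(\lambda)$. The determinant character $\chi$ of $V_k(\lambda)$ then lies in $H^0(dD_0)$, where $d=\dim V_k(\lambda)$. So $dD_0+\operatorname{div}\chi$ is effective, ample and supported on the boundary. Let $D$ be a multiple of it whose section ring is generated in degree one.

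Write $H^0(jD)=\bigoplus_{\lambda\in\pi_j}M(\lambda)$. Then $0\in\pi_1$ and $\pi_i+\pi_j\subset\pi_{i+j}$. Each graded piece is a subcoalgebra of $k[G]$, so the affine cone over $X$ is a monoid.

Each $\pi_j$ is *saturated*, meaning downward closed in the dominance order on $\Lambda^+$. Indeed, the valuation of a boundary divisor is constant on $M(\lambda)\setminus0$, and its value is a linear function $\beta(\lambda)$. For regular $\lambda$ we have $V_k(2\lambda-\alpha_i)\subset V_k(\lambda)^{\otimes2}$, so $\beta(\alpha_i)\le0$.

**The integral form.** For a finite saturated set $\pi$, let $\mathbf O_A(\pi)$ be spanned by the duals of the elements of $\dot B[\lambda]$ with $\lambda\in\pi$. It has rank $\sum_{\lambda\in\pi}(\dim V_k(\lambda))^2$. Over $\mathbb Q(v)$, and over $k$ with $v=1$, it is the span of the matrix coefficients of the $V(\lambda)$ with $\lambda\in\pi$ [L1, Chapter 29].

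Hence $\mathbf O_A(\pi_i)\mathbf O_A(\pi_j)\subset\mathbf O_A(\pi_{i+j})$ for $A=\mathbb Q(v)$. This is a vanishing statement for structure constants, so it holds for every $A$. Put
$$R_A=\bigoplus_j\mathbf O_A(\pi_j)z^j.$$

Let $R'\subset R_{\mathbb Z}$ be the subring generated in degree one, so that $R'_{\mathbb Q}=R_{\mathbb Q}$. By spreading out, for large $p$:

- $\operatorname{Proj}R'$ is smooth over $\mathbb Z_{(p)}$;
- $R'/p$ is a domain;
- $G_{\mathbb F_p}\times\mathbb A^1\to\operatorname{Spec}R'/p$ is dominant.

So $R'/p\to R_{\mathbb F_p}$ is injective. Comparing ranks gives $R'\otimes\mathbb Z_{(p)}=R$. Thus $R$ satisfies the hypotheses of §7.

**Compatibility with Frobenius.** For $A=\mathfrak o$ and $v\in\{1,\zeta\}$, we claim that
$$\mathbf O_A(\pi)=\{x\in\mathbf O_A:\ x(\dot U_A1_\mu\dot U_A)=0\text{ for all }\mu\in\Lambda^+\setminus\pi\}.\tag{8.1}$$
The inclusion $\subset$ holds over $\mathbb Q(v)$ because $\pi$ is saturated. It therefore holds for every $A$.

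The right side has torsion-free quotient in $\mathbf O_A$, so its reduction embeds in $\mathbb F_p[G]$. The image lies in the largest submodule whose dominant weights all belong to $\pi$. By a theorem of Donkin [Ja, II.A], that submodule has dimension $\sum_{\lambda\in\pi}(\dim V_k(\lambda))^2$. The left side of (8.1) is a direct summand of $\mathbf O_A$ of this rank, so equality holds.

Now let $x\in\mathbf O_1(\pi_j)$. By (Q3) and (8.1), $\varphi(x)$ kills $\dot U_\zeta1_\mu\dot U_\zeta$ for every dominant $\mu\notin\ell\pi_j$. Since $\ell\pi_j\subset\pi_{\ell j}$, a second use of (8.1) gives $\varphi(R_j)\subset S_{\ell j}$.

Take $t=z$, $s=z$ and $\sigma=\mathrm{id}$. Proposition 7.2 gives $\operatorname{Ddim}X\le n$. This completes the proof of Theorem A. ∎
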